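\documentclass[11pt]{article}
\usepackage[letterpaper]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[numbers]{natbib}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newt em*{conjecture*}{Multipodality conjecture}

\newcommand{\krein}{{Kre\v{\i}n }}
\newcommand{\cH}{\mathcal H}

\begin{document}
\title{Entropy Maximization Beyond Block Models\\ Using Graph Root Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Prescribing the densities of finitely many subgraphs is a basic way to specify a large random network. The multipodality conjecture, which goes back to Radin, Ren and Sadun, predicts that the graphon of maximum entropy is a stochastic block model whenever the prescribed densities lie in the interior of their feasible region. We disprove this conjecture. For every edge density in $(0,1)$ we construct a finite family of connected graphs and a curve of interior constraint values at which the unique maximizer is a real analytic graphon of infinite rank. Along the way we answer a question of Lov\'asz and Szegedy by showing that a non-constant smooth graphon can be finitely forcible. One example is $1/(5-4\cos 2\pi(x-y))$, and finitely forcible analytic graphons are uniformly dense among continuous graphons. The proofs represent the nodes as random vectors, following Lei's graph root distributions, and use finitely many densities to determine first the support and then the law of these vectors.
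\end{abstract}

\section{Introduction}
A large network is often described by a few summary statistics, such as the densities of edges, triangles and other small subgraphs. It is natural to ask what a typical network with given statistics looks like. For dense networks this question can be studied in the language of graphons, and we refer to \citep{Lovasz12} for a general account.

The link between the statistics and the typical structure is a variational principle \citep{CV11,RS13}. Almost all large graphs with prescribed subgraph densities are close to a graphon that maximizes the entropy subject to these densities. The optimization is infinite dimensional and not convex. Nevertheless, the simulations of Radin, Ren and Sadun \citep{RRS14} produced only step functions, that is, stochastic block models. Such maximizers are called \emph{multipodal}. Kenyon, Radin, Ren and Sadun \citep{KRRS17} proved multipodality for edge and star constraints in the interior of the feasible region. They also showed that it can fail on the boundary, where the constraints may leave only one graphon. The statement that it always holds in the interior is the multipodality conjecture.

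The aim of this paper is to show that the conjecture is false. Our main tool is the graph root distribution of Lei \citep{Lei21}, which represents the nodes as random vectors and the kernel as their possibly indefinite inner product. A kernel then consists of two pieces of information: a set on which the vectors lie, and a probability measure on that set. We use a kernel for which one polynomial identity determines the set and one further density determines the measure.

Our contributions are the following.
\begin{enumerate}
\item We show that the graphon $1/(5-4\cos2\pi(x-y))$ is determined, up to weak isomorphism, by the densities of graphs with at most $18$ vertices (Theorem~\ref{thm:circle}). Lov\'asz and Szegedy \citep{LS11} asked whether any non-constant continuous, or smooth, function on $[0,1]^2$ is finitely forcible. The answer is yes, even for real analytic functions.
\item We show that every continuous graphon is a uniform limit of finitely forcible real analytic graphons of infinite rank (Theorem~\ref{thm:dense}).
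\item For every $p\in(0,1)$ we give a finite family of connected graphs, including the edge, and a curve of interior constraint values with edge density $p$, at which the unique entropy maximizer is real analytic and has infinite rank (Theorem~\ref{thm:main}). Typical graphs with these densities are close to this maximizer, and the maximum entropy is discontinuous at these interior points (Corollary~\ref{cor:typical}).
\end{enumerate}

\subsection*{Related work.}
Apart from star constraints, multipodality has been proved in several parts of the edge--triangle model: on the boundary \citep{RS13}, near the Erd\H os--R\'enyi curve \citep{KRRS18,NRS23}, and near the boundary \citep{RS24}. Two-block optimizers for upper tails are studied in \citep{LIKNY26}. Alvarado, Ramon and Wang \citep{ARW26} study the conjecture for multi-relational graphons and survey its history. The closest earlier work on the negative side is \citep[Section~7]{KRRS17}. There a finitely forcible threshold graphon gives a boundary point with no multipodal maximizer, near which the number of blocks is unbounded. We know of no earlier counterexample at an interior point.

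The study of forcible graphons began with quasirandom graphs \citep{CGW89} and step functions \citep{LSos08}. Lov\'asz and Szegedy \citep{LS11} found the first examples that are not step functions. They also proved that a finitely forcible graphon of finite rank must be a step function, which rules out non-constant polynomials. Every graphon occurs as a part of a finitely forcible one \citep{CKM18,KLNS20}, but those constructions are glued from parts of different constant degrees and so are not continuous. We know of no earlier answer to the question about continuous graphons.

Several ingredients are borrowed. Forcing an identity by integrating its square, and using degrees as coordinates, come from \citep{LS11}. Identifying a uniform measure through a positive definite kernel is classical \citep{Schoenberg42}. Disjoint unions were used to fill open sets of densities by Erd\H os, Lov\'asz and Spencer \citep{ELS79}. Density inequalities near a constant graphon were studied by Lov\'asz \citep{Lovasz11}, and graphs with no homomorphisms between them are standard markers \citep{HN04}.

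\section{Background}
\subsection{Subgraph densities and entropy maximizers}
All graphs are finite and simple, with $v(G)$ vertices and $e(G)$ edges. A \emph{kernel} is a bounded symmetric measurable function $U:[0,1]^2\to\mathbb R$, and a \emph{graphon} is a kernel with values in $[0,1]$. We also regard $U$ as an integral operator on $L^2=L^2([0,1])$. The density of $G$ in $U$ is
$$
t(G,U)=\int \prod_{ij\in E(G)}U(x_i,x_j)\prod_{i\in V(G)}dx_i\,.
$$
If $G$ has a root, $t_x(G,U)$ denotes the same integral with the root variable fixed at $x$. We write $G_1G_2$ for the disjoint union of two rooted graphs with their roots identified, so that
\begin{equation}\label{eq:glue}
t_x(G_1G_2,U)=t_x(G_1,U)\,t_x(G_2,U)\,.
\end{equation}
The row of $x$ is $U_x=U(x,\cdot)\in L^2$, and its degree is $d_U(x)=\int U(x,y)\,dy$.

Two kernels are \emph{weakly isomorphic} if all their densities agree. In particular $U^\psi(x,y)=U(\psi(x),\psi(y))$ is weakly isomorphic to $U$ whenever $\psi$ is measure preserving. Weakly isomorphic graphons have cut distance $\delta_\square$ zero, and they have the same nonzero spectrum \citep{Lovasz12}.

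\begin{definition}[Finite forcibility]
A graphon $W$ is \emph{finitely forcible} if there is a finite family $\mathcal F$ of graphs such that every graphon $U$ with $t(G,U)=t(G,W)$ for all $G\in\mathcal F$ is weakly isomorphic to $W$.
\end{definition}

Let $h(u)=-u\log u-(1-u)\log(1-u)$. The entropy of a graphon is $S(U)=\iint h(U(x,y))\,dxdy$. It is invariant under weak isomorphism.

\begin{definition}[Phase space and maximizers]
For a finite family $\cH$ of graphs put $\tau(U)=(t(G,U))_{G\in\cH}$. The \emph{phase space} is the set $\{\tau(U):U\text{ a graphon}\}\subset\mathbb R^{\cH}$. For $\tau$ in the phase space let
$$s(\tau)=\sup\{S(U):\tau(U)=\tau\}\,.$$
A graphon attaining this supremum is an \emph{entropy maximizer} at $\tau$.
\end{definition}

\begin{conjecture*}
For every finite family $\cH$ and every interior point $\tau$ of its phase space, the entropy maximizers at $\tau$ are step functions.
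\end{conjecture*}

\subsection{Graph root distributions}\label{sec:root}
Let a kernel $U$ have positive eigenvalues $\lambda_j$ and negative eigenvalues $-\gamma_j$, with orthonormal eigenfunctions $\phi_j$ and $\chi_j$. Lei \citep{Lei21} assigns to the node $x$ the pair of sequences
$$
X(x)=(\lambda_j^{1/2}\phi_j(x))_j\,,\qquad Y(x)=(\gamma_j^{1/2}\chi_j(x))_j\,.
$$
For trace-class $U$ these are square summable, and $U(x,y)=\langle X(x),X(y)\rangle-\langle Y(x),Y(y)\rangle$ is a \krein inner product. The law of $(X,Y)$ is the \emph{graph root distribution}. For every kernel, the triangle density sees the signs of the two components:
\begin{equation}\label{eq:triangle}
t(K_3,U)=\sum_j\lambda_j^3-\sum_j\gamma_j^3\,.
\end{equation}
We prove directly everything that we need about root distributions. The following three cases are relevant.

\paragraph{Block models: finitely many atoms.} The root distribution of a step function has finite support, and the kernel has finite rank. Hence a graphon of infinite rank is not weakly isomorphic to a step function.

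\paragraph{Codegree kernels: the law of the rows.} The codegree kernel $a_U(x,y)=\langle U_x,U_y\rangle$ is the kernel of the operator $U^2$, and the rows serve as its root vectors. We denote by $J_U\subset L^2$ the support of the law of $U_x$. A continuous function of several rows that vanishes almost everywhere vanishes on all tuples from $J_U$. This includes tuples with repeated entries.

\paragraph{Poisson kernels: a closed curve.} For $0<r<1$ let
$$
P_r(x,y)=\sum_{k\in\mathbb Z}r^{|k|}e^{2\pi ik(x-y)}=\frac{1-r^2}{1-2r\cos2\pi(x-y)+r^2}\,.
$$
This kernel is positive definite, has eigenvalues $r^{|k|}$, and satisfies $a_{P_r}=P_{r^2}$. Its root vectors trace a closed curve spanning an infinite dimensional space. The mean of a measure on this curve determines the measure. Indeed, for any measurable $\psi:[0,1]\to[0,1)$,
\begin{equation}\label{eq:mean}
\iint P_r(\psi(x),\psi(y))\,dxdy=1+2\sum_{k\ge1}r^k\left|\int e^{2\pi ik\psi(x)}dx\right|^2,
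\end{equation}
and this equals $1$ only if $\psi$ is measure preserving. On the other hand, a rational function of $P_r$ equals $\cos2\pi(x-y)$, whose root vectors lie in the plane. This combination of infinite and finite dimension is what makes forcing possible.

\subsection{What finitely many densities can certify}
We use three elementary facts, all of which go back to \citep{LS11}.
\begin{itemize}
\item[(F1)] Let $D$ be a polynomial of degree at most $k$ in the quantities $a_U(x_i,x_j)$, $1\le i<j\le m$. Then $\int D^2\,dx_1\cdots dx_m$ is a linear combination, not depending on $U$, of densities of graphs with at most $m+2k$ vertices. Each factor $a_U(x_i,x_j)$ adds one vertex joined to $i$ and $j$.
\item[(F2)] A kernel $D$ vanishes almost everywhere if and only if $t(C_4,D)=0$, because $t(C_4,D)$ is the sum of the fourth powers of its eigenvalues.
\item[(F3)] For constants $\alpha,\beta$, the density $t(G,\alpha U+\beta)$ is a linear combination of the densities in $U$ of the spanning subgraphs of $G$.
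\end{itemize}

\section{Existence and density of analytic forcible graphons}\label{sec:forcing}

\subsection{Existence}
From now on let
$$
P(x,y)=P_{1/2}(x,y)=\frac{3}{5-4\cos2\pi(x-y)}\,.
$$
It takes values in $[1/3,3]$, so $P/3$ is a graphon.

\begin{theorem}[An analytic forcible graphon]\label{thm:circle}
Let $U$ be a kernel with $t(G,U)=t(G,P)$ for all graphs $G$ with at most $18$ vertices. Then $U=P^\psi$ almost everywhere for a measure preserving map $\psi$. Consequently, every graphon of the form $\alpha P+\beta$ with $\alpha\ne0$ is forced by the graphs with at most $18$ vertices.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
The last statement follows from the first and (F3). We prove the first in five steps, writing $J=J_U$.

\emph{Step 1: two identities.} The edge and the path with two edges give $\int d_U=\int d_U^2=1$. So $d_U=1$ almost everywhere, and $\langle w,1\rangle=1$ for all $w\in J$.

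For $b\ne0$ put $c(b)=(17-15/b)/8$. Since $a_P=P_{1/4}=15/(17-8\cos2\pi(x-y))$, we have $c(a_P(x,y))=\cos2\pi(x-y)$. For numbers $c_{ij}$, $1\le i<j\le4$, define
$$
\Delta=c_{34}(1-c_{12}^2)-c_{13}c_{14}-c_{23}c_{24}+c_{12}(c_{13}c_{24}+c_{14}c_{23})\,.
$$
This is the minor with rows $1,2,3$ and columns $1,2,4$ of the symmetric matrix with unit diagonal and off-diagonal entries $c_{ij}$. It vanishes when the $c_{ij}$ are the inner products of four unit vectors in the plane.

Substitute $c_{ij}=c(a_{ij})$ in $\Delta$ and multiply by $a_{12}^2a_{13}a_{14}a_{23}a_{24}a_{34}$. The result is a polynomial $D$ of degree at most $7$, which vanishes at $a_{ij}=a_P(x_i,x_j)$. By (F1) it vanishes almost everywhere at $a_{ij}=a_U(x_i,x_j)$. By continuity,
\begin{equation}\label{eq:D}
D=0\quad\text{at }a_{ij}=\langle w_i,w_j\rangle\,,\quad\text{for all }w_1,w_2,w_3,w_4\in J\,.
\end{equation}

\emph{Step 2: the rows have equal norms.} Take all four points in \eqref{eq:D} equal to $w$. Then $a_{ij}=\|w\|^2\ge\langle w,1\rangle^2=1$, so $c=c(\|w\|^2)\ge1/4$. In this case $\Delta=c(1-c)^2$. Hence $c=1$, which means $\|w\|^2=5/3$ and $\|w-1\|^2=2/3$.

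It follows that $\langle w,w'\rangle=1+\langle w-1,w'-1\rangle$ lies in $[1/3,5/3]$ for all $w,w'\in J$. So $c(w,w'):=c(\langle w,w'\rangle)$ is well defined, and $c(w,w')\le1$ with equality only when $w=w'$. Dividing \eqref{eq:D} by the nonzero factors gives $\Delta=0$ for all quadruples from $J$.

\emph{Step 3: a planar root.} Suppose that $J$ has at most two points. Then $U^2$ has rank at most two, trace $5/3$, and the eigenvalue $1$. This gives $t(C_4,U)=1+(2/3)^2=13/9$, whereas $t(C_4,P)=\sum_k16^{-|k|}=17/15$. So $J$ contains three distinct points $w_1,w_2,w_3$. With $w_4=w_3$, the identity $\Delta=0$ reads
$$
1+2c_{12}c_{13}c_{23}-c_{12}^2-c_{13}^2-c_{23}^2=0\,.
$$
This is impossible if $c_{12},c_{13},c_{23}$ are all at most $-1$. After renaming the points we therefore have $|c_{12}|<1$.

Choose unit vectors $e_1,e_2\in\mathbb R^2$ with $\langle e_1,e_2\rangle=c_{12}$. For $w\in J$ define $z(w)\in\mathbb R^2$ by $\langle z(w),e_i\rangle=c(w_i,w)$, $i=1,2$. For arbitrary $w_3,w_4\in J$, inverting the Gram matrix of $e_1,e_2$ and using $\Delta=0$ gives
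$$
\langle z(w_3),z(w_4)\rangle=\frac{c_{13}c_{14}+c_{23}c_{24}-c_{12}(c_{13}c_{24}+c_{14}c_{23})}{1-c_{12}^2}=c_{34}\,.
$$
In particular $z$ maps $J$ continuously into the unit circle. Write $z(U_x)=(\cos2\pi\psi(x),\sin2\pi\psi(x))$ with $\psi(x)\in[0,1)$. Then
\begin{equation}\label{eq:codeg}
a_U(x,y)=P_{1/4}(\psi(x),\psi(y))\quad\text{almost everywhere.}
\end{equation}

\emph{Step 4: the root distribution is uniform.} We have $\iint a_U=\int d_U^2=1$. By \eqref{eq:codeg} and \eqref{eq:mean}, the map $\psi$ is measure preserving.

\emph{Step 5: the negative component vanishes.} Equation \eqref{eq:codeg} now says that $U^2=(P^\psi)^2$ as operators. Since $P^\psi$ is positive semidefinite, $P^\psi=|U|$. In the notation of Section~\ref{sec:root} applied to $U$, this gives $t(K_3,P)=\sum_j\lambda_j^3+\sum_j\gamma_j^3$. Comparing with \eqref{eq:triangle} shows that $U$ has no negative eigenvalue. Hence $U=|U|=P^\psi$.
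\end{proof}

\subsection{How common are analytic forcible graphons?}
The rotational symmetry of $P$ will be essential in Section~\ref{sec:entropy}, but it is not needed for forcibility.

\begin{theorem}[Density]\label{thm:dense}
For every continuous graphon $W_0$ and every $\epsilon>0$ there is a finitely forcible graphon $W$ that is real analytic on $[0,1]^2$, has infinite rank, and satisfies $\|W-W_0\|_\infty<\epsilon$.
\end{theorem}

We outline the argument here and give the details in Appendix~\ref{app:dense}. First approximate $W_0$ by a generic polynomial in $\cos\pi x$ and $\cos\pi y$. For such a kernel, $\cos\pi x$ is a linear combination of rooted path densities, so each node carries a coordinate that densities can read. Then add a small positive semidefinite rational kernel whose root vectors contain all the remaining cosines. Finitely many densities confine the root distribution to the intended curve and fix its first few moments. The edge density then says that the mean of the remaining coordinates is zero, which fixes all other moments at once.

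\section{Entropy maximizers in the interior of the phase space}\label{sec:entropy}
Fix $p\in(0,1)$. Our maximizers will be
\begin{equation}\label{eq:W}
W_\epsilon(x,y)=p+\epsilon\,\big(P(x,y)-1\big)\,,
\end{equation}
which for small $\epsilon>0$ are real analytic graphons with edge density $p$ and infinite rank.

Constraining all graphs with at most $18$ vertices would not give a counterexample. The nonnegative expression $\int d_U^2-(\int d_U)^2$ vanishes at $W_\epsilon$, so the constraint values would lie on the boundary. We therefore attach large \emph{markers} to these graphs. For graphons near the constant $p$, the constraints will make the markers contribute known constant factors, so that Theorem~\ref{thm:circle} applies. For graphons far from $p$, the markers will let us adjust all the constrained densities independently. Graphons of the second kind place the constraint values in the interior, but they have less entropy.

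\subsection{The family of constraints}
Let $H_1,\dots,H_n$ list the connected graphs with between $2$ and $18$ vertices, each with an arbitrarily chosen root. Indices are read cyclically in $\{1,\dots,n\}$. Choose an integer $\kappa\ge2$ and a number $\sigma\in(0,1)$ such that
$$
\sigma^2<p<(1-1/\kappa)(1-\sigma)^2\,.
$$
For an integer $N>5n+\kappa+18$ put
$$
v=N+5n\,,\qquad e_*=\binom{N-n}{2}\,,\qquad \lambda=\frac{\sigma}{15nv}\,.
$$
As $N\to\infty$, the quantity $e_*$ grows like $N^2/2$ while $v\log(1/\lambda)=O(N\log N)$. So we may fix $N$ with
\begin{equation}\label{eq:N}
16\,v\,p^{e_*}\le\lambda^{5v}\,.
\end{equation}

Recall that the \emph{join} of disjoint graphs adds all edges between different ones, and that clique numbers and chromatic numbers add under joins.

\begin{definition}[Markers]
For $1\le j\le n$, take the join of $2j$ five-cycles and a complete graph on $N-5j-1$ vertices, and add $5(n-j)$ isolated vertices. Call this graph $L_j$. The \emph{marker} $M_j$ is obtained by adding a root adjacent to every vertex of $L_j$.
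\end{definition}

Each marker has $v$ vertices. The clique number of $M_j$ is $N-j$ and its chromatic number is $N+j$. In particular $e(M_j)\ge e_*$. With the gluing notation of \eqref{eq:glue}, define
$$
B_j=M_j^4M_{j+1}\,,\qquad F_j=H_jM_jM_{j+2}\,,\qquad
\cH=\{K_2\}\cup\{M_j,B_j,F_j:1\le j\le n\}\,.
$$
All these graphs are connected and have at most $5v$ vertices. For $G\in\cH\setminus\{K_2\}$, let $I(G)$ be the set of indices of the markers used in $G$. The $3n$ sets $\{j\}$, $\{j,j+1\}$ and $\{j,j+2\}$ are distinct, since $n\ge5$.

\begin{lemma}[Markers are recognized]\label{lem:marker}
Let $G,G'\in\cH\setminus\{K_2\}$. If there is a homomorphism from $G'$ to $G$, then $I(G')\subseteq I(G)$, and the image of every such homomorphism contains the root of $G$.
\end{lemma}

Proofs of this lemma and of the next two propositions are given in Appendix~\ref{app:entropy}.

\subsection{Identifiability near the constant graphon}
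When $U$ is close to $p$, every rooted marker density is close to a constant times $d_U(x)^{v-1}$, uniformly in $x$. After normalization, the vector of rooted marker densities therefore lies near the diagonal of $\mathbb R^n$. Consider the polynomial
\begin{equation}\label{eq:Psi}
\Psi(y)=\sum_{j=1}^n\big(y_j^4y_{j+1}-5y_j+4\big)\,.
\end{equation}
Near the relevant part of the diagonal it is positive, except at $(1,\dots,1)$. It is negative at $(y_1,0,\dots,0)$ for large $y_1$. So it yields a density inequality that is valid locally but need not be valid globally.

\begin{proposition}[Local identifiability]\label{pro:local}
There are $\epsilon_1,\eta>0$ such that the following hold for all $0<\epsilon<\epsilon_1$ and all graphons $U$ with $\|U-p\|_1\le\eta$.
\begin{enumerate}[label=(\roman*)]
\item We have
$$\sum_{j=1}^n\left(\frac{t(B_j,U)}{t(B_j,W_\epsilon)}-5\,\frac{t(M_j,U)}{t(M_j,W_\epsilon)}+4\right)\ge0\,.$$
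\item If $\tau(U)=\tau(W_\epsilon)$, then $U$ is weakly isomorphic to $W_\epsilon$.
\end{enumerate}
\end{proposition}

\subsection{An open box of feasible densities}
Let $\mathcal B\subset\mathbb R^{\cH}$ be the open box defined by
$$
\sigma^2<\tau_{K_2}<(1-1/\kappa)(1-\sigma)^2\,,\qquad
\tfrac12\,p^{e(G)}<\tau_G<2\,p^{e(G)}\quad\text{for }G\ne K_2\,.
$$
It contains the density vector of the constant graphon $p$.

\begin{proposition}[Feasibility]\label{pro:box}
Every point of $\mathcal B$ is the density vector of a graphon.
\end{proposition}

The graphon is a disjoint union of one small blow-up of each graph in $\cH\setminus\{K_2\}$ and one large $\kappa$-partite part. Lemma~\ref{lem:marker} makes the resulting system of equations triangular. The markers have so many edges that very small blow-ups are enough.

\subsection{Failure of multipodality}
The two propositions give our main result.

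\begin{theorem}[A non-block maximizer at interior constraints]\label{thm:main}
For every $p\in(0,1)$ there are a finite family $\cH$ of connected graphs, containing $K_2$, and $\epsilon_0>0$ such that the following hold for all $0<\epsilon<\epsilon_0$.
\begin{enumerate}[label=(\alph*)]
\item The point $\tau(W_\epsilon)$ is interior to the phase space of $\cH$.
\item The graphon $W_\epsilon$ in \eqref{eq:W} is, up to weak isomorphism, the unique entropy maximizer at $\tau(W_\epsilon)$.
\end{enumerate}
In particular no entropy maximizer at this point is a step function, and the multipodality conjecture is false.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As $\epsilon\to0$, the graphon $W_\epsilon$ tends to $p$ uniformly. So for small $\epsilon$ we have $\epsilon<\epsilon_1$, $\tau(W_\epsilon)\in\mathcal B$, and
\begin{equation}\label{eq:gap}
S(W_\epsilon)>h(p)-2\eta^2\,.
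\end{equation}
Part (a) follows from Proposition~\ref{pro:box}.

Since $h''\le-4$, we have $h(u)\le h(p)+h'(p)(u-p)-2(u-p)^2$ on $[0,1]$. Hence every graphon $U$ with edge density $p$ satisfies
\begin{equation}\label{eq:concave}
S(U)\le h(p)-2\|U-p\|_2^2\le h(p)-2\|U-p\|_1^2\,.
\end{equation}
Suppose that $\tau(U)=\tau(W_\epsilon)$ and $S(U)\ge S(W_\epsilon)$. By \eqref{eq:gap} and \eqref{eq:concave} we have $\|U-p\|_1<\eta$. Proposition~\ref{pro:local}(ii) shows that $U$ is weakly isomorphic to $W_\epsilon$. This proves (b). The last statement holds because $W_\epsilon$ has infinite rank.
\end{proof}

\begin{corollary}[Typical graphs and the entropy function]\label{cor:typical}
Let $0<\epsilon<\epsilon_0$ and $\tau=\tau(W_\epsilon)$.
\begin{enumerate}[label=(\alph*)]
\item For every $\gamma>0$ there is $\delta_0>0$ with the following property. If $0<\delta<\delta_0$ and $\mathbb G_m$ is uniform among the graphs on $m$ labeled vertices with $\|\tau(\mathbb G_m)-\tau\|_\infty<\delta$, then $\mathbb P(\delta_\square(\mathbb G_m,W_\epsilon)\ge\gamma)\to0$ as $m\to\infty$.
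\item The function $s$ is discontinuous at the interior point $\tau$.
\end{enumerate}
\end{corollary}

\section{Discussion}

\paragraph{Singular maximizers and generic constraints} By Proposition~\ref{pro:local}(i), the graphon $W_\epsilon$ is a local minimum of a nontrivial linear combination of the constrained densities. These densities therefore cannot be varied independently at $W_\epsilon$, which makes it a singular maximizer in the sense of \citep{RS24}. Our counterexamples form a curve, which has measure zero in the phase space. They are compatible with multipodality for almost all constraint values, or at nonsingular maximizers. They show that being in the interior cannot replace a hypothesis of this kind.

\paragraph{Small families of constraints} The family $\cH$ is explicit but very large, and we have made no attempt to shrink it. Our construction says nothing about the edge--triangle model, or about any other model with only two constraints. It would be interesting to know the smallest number of constraints for which multipodality fails at an interior point.

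\paragraph{Which analytic graphons are forcible?} Both constructions in Section~\ref{sec:forcing} combine an algebraic relation, which confines the root vectors to a curve, with infinitely many eigenvalues of one sign, which make the law on this curve identifiable from its mean. In both cases the relevant integrals are algebraic functions of the node coordinates. We do not know whether a graphon such as $1/(1+x+y)$, whose degree function is transcendental, is finitely forcible.

\appendix

\section{Proofs for Section~\ref{sec:forcing}}\label{app:dense}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $T_k$ be the Chebyshev polynomials and $g_k(x)=\cos k\pi x=T_k(\cos\pi x)$. The functions $g_k$ are orthogonal in $L^2$, and $g_0=1$.

\emph{The finite rank part.} By the Stone--Weierstrass theorem there are $\ell\ge2$ and a symmetric matrix $A$ such that
$$
F(x,y)=\sum_{0\le j,k<\ell}A_{jk}\,g_j(x)g_k(y)
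$$
satisfies $0<F<1$ on $[0,1]^2$ and $\|F-W_0\|_\infty<\epsilon/2$. The operator $F$ maps $V=\mathrm{span}(g_0,\dots,g_{\ell-1})$ into itself. The functions $1,F1,\dots,F^{\ell-1}1$ span $V$ exactly when a certain polynomial in $A$ is nonzero. This polynomial does not vanish identically, as is seen by taking $A$ tridiagonal with nonzero off-diagonal entries. After a small perturbation of $A$ we may therefore assume that these functions span $V$. Then
$$
\cos\pi x=\sum_{j<\ell}\beta_j\,(F^j1)(x)
$$
for some numbers $\beta_j$. Put $L=\max(1,\sum_j|\beta_j|)$. For any graphon $U$ define
$$
\xi_U(x)=\sum_{j<\ell}\beta_j\,(U^j1)(x)\in[-L,L]\,.
$$
Here $(U^j1)(x)$ is the rooted density of a path with $j$ edges, rooted at an end.

\emph{The infinite rank part.} Let $0<r<1/(4L^2)$. For $s,t\in[-L,L]$ write $2s=\zeta+\zeta^{-1}$ and $2t=\omega+\omega^{-1}$. Then $|\zeta^{\pm1}|,|\omega^{\pm1}|\le2L$ and $T_k(s)=(\zeta^k+\zeta^{-k})/2$. So the series
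$$
\sum_{k\ge0}r^kT_k(s)T_k(t)=\frac14\sum_{\pm,\pm}\frac1{1-r\zeta^{\pm1}\omega^{\pm1}}
$$
converges uniformly on $[-L,L]^2$. Its common denominator $Q=\prod_{\pm,\pm}(1-r\zeta^{\pm1}\omega^{\pm1})$ and the corresponding numerator are invariant under $\zeta\mapsto\zeta^{-1}$ and $\omega\mapsto\omega^{-1}$. They are therefore real symmetric polynomials in $(s,t)$, and $Q$ has no zero on $[-L,L]^2$. It follows that
$$
R(s,t)=\sum_{0\le j,k<\ell}A_{jk}T_j(s)T_k(t)+\sum_{k\ge\ell}r^kT_k(s)T_k(t)
$$
equals $\tilde Q(s,t)/Q(s,t)$ on $[-L,L]^2$ for a real symmetric polynomial $\tilde Q$.

Put $W(x,y)=R(\cos\pi x,\cos\pi y)$. For small $r$ this is a graphon within $\epsilon$ of $W_0$, and it is real analytic. It has infinite rank, because $Wg_k=\frac12r^kg_k$ for $k\ge\ell$. The operators $W$ and $F$ agree on $V$, so $\xi_W(x)=\cos\pi x$.

\emph{Forcing the support.} For a graphon $U$ let
$$
D_U(x,y)=Q(\xi_U(x),\xi_U(y))\,U(x,y)-\tilde Q(\xi_U(x),\xi_U(y))\,.
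$$
On expansion, $t(C_4,D_U)$ is a fixed linear combination of densities in $U$ of finitely many simple graphs, namely subgraphs of $C_4$ with paths attached. Similarly, $\int T_k(\xi_U(x))\,dx$ is a fixed linear combination of densities of trees. Let $\mathcal F$ consist of $K_2$, the graphs occurring in $t(C_4,D_U)$, and the trees occurring for $1\le k<\ell$.

Suppose that $U$ and $W$ have the same $\mathcal F$-densities. Since $D_W=0$, fact (F2) gives $D_U=0$. As $Q$ has no zero on $[-L,L]^2$,
$$
U(x,y)=R(\xi_U(x),\xi_U(y))\quad\text{almost everywhere.}
$$

\emph{Forcing the law.} Put $\mu_k=\int T_k(\xi_U(x))\,dx$. The tree densities give $\mu_k=\int g_k=0$ for $1\le k<\ell$. Therefore
$$
A_{00}=t(K_2,W)=t(K_2,U)=A_{00}+\sum_{k\ge\ell}r^k\mu_k^2\,,
$$
and $\mu_k=0$ for all $k\ge1$. The bounded random variables $\xi_U(x)$ and $\cos\pi x$ thus have the same moments, and hence the same law. So $\xi_U=\cos\pi\psi$ almost everywhere for a measure preserving map $\psi$, and $U=W^\psi$.
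\end{proof}

\section{Proofs for Section~\ref{sec:entropy}}\label{app:entropy}

\begin{proof}[Proof of Lemma~\ref{lem:marker}]
The graph $G$ is glued from \emph{pieces}, which are markers or one of the $H_i$, and distinct pieces share only the root. Since $G'$ contains $M_j$ for each $j\in I(G')$, it suffices to consider a homomorphism $\varphi$ from $M_j$ to $G$.

Let $M_j^\circ$ be $M_j$ without its $5(n-j)$ vertices of degree one. It has clique number $N-j$ and chromatic number $N+j$. It also has two vertices $u,u'$ that are adjacent to all its other vertices: the root, and any vertex of the complete graph used to build $L_j$. The images $\varphi(u)$ and $\varphi(u')$ are distinct, so one of them is a non-root vertex $y$ of $G$. Every vertex of $M_j^\circ$ is mapped to $y$ or to a neighbor of $y$. Hence $\varphi$ maps $M_j^\circ$ into the piece containing $y$.

This piece is not one of the $H_i$, whose chromatic numbers are at most $18$. So it is a marker $M_k$. Homomorphisms do not decrease the clique number or the chromatic number, so $N-j\le N-k$ and $N+j\le N+k$. Thus $k=j$ and $j\in I(G)$. Finally, $M_j$ without its root has chromatic number $N+j-1$, so the image of $\varphi$ contains the root.
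\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:local}]
We first examine $\Psi$ in \eqref{eq:Psi}. At $\mathbf 1=(1,\dots,1)$ its value is $0$ and each partial derivative is $4+1-5=0$. Its Hessian there has diagonal entries $12$, entries $4$ at cyclically adjacent indices, and zeros elsewhere. This matrix is strictly diagonally dominant, hence positive definite. So $\Psi>0$ on a punctured neighborhood of $\mathbf 1$. On the diagonal,
$$
\Psi(u\mathbf 1)=n(u^5-5u+4)>0\quad\text{for }u\ge0,\ u\ne1\,.
$$
Let $\Sigma=\{u\mathbf 1:0\le u\le p^{1-v}\}$. By compactness there is $\theta>0$ such that
\begin{equation}\label{eq:pos}
\Psi(y)>0\quad\text{whenever }y\ne\mathbf 1\text{ is within $\ell^\infty$-distance $\theta$ of }\Sigma\,.
\end{equation}

Next, the root of $M_j$ is adjacent to all $v-1$ vertices of $L_j$, so
$$
t_x(M_j,U)=\int\prod_{i\in V(L_j)}U(x,y_i)\prod_{ik\in E(L_j)}U(y_i,y_k)\prod_{i\in V(L_j)}dy_i\,.
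$$
Replace the factors of the second product by $p$, one at a time. All factors lie in $[0,1]$, so for every $x$,
\begin{equation}\label{eq:rooted}
\big|t_x(M_j,U)-p^{e(L_j)}d_U(x)^{v-1}\big|\le e(L_j)\,\|U-p\|_1\,.
\end{equation}

The graphon $W_\epsilon$ is invariant under the rotations $x\mapsto x+a\pmod 1$. Hence $t_x(M_j,W_\epsilon)$ is a number $m_j$ that does not depend on $x$. As $\epsilon\to0$, it tends to $p^{e(L_j)+v-1}$. Put
$$
y_j(x)=t_x(M_j,U)/m_j\,,\qquad u(x)=(d_U(x)/p)^{v-1}\in[0,p^{1-v}]\,.
$$
By \eqref{eq:rooted} we can choose $\epsilon_1$ and $\eta$ such that $|y_j(x)-u(x)|\le\theta$ for all $j$ and $x$, whenever $\epsilon<\epsilon_1$ and $\|U-p\|_1\le\eta$. Then \eqref{eq:pos} gives $\Psi(y(x))\ge0$, with equality only if $y(x)=\mathbf 1$.

By \eqref{eq:glue},
$$
\int y_j\,dx=\frac{t(M_j,U)}{t(M_j,W_\epsilon)}\,,\qquad
\int y_j^4y_{j+1}\,dx=\frac{t(B_j,U)}{t(B_j,W_\epsilon)}\,.
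$$
So the sum in (i) equals $\int\Psi(y(x))\,dx$, which proves (i).

If $\tau(U)=\tau(W_\epsilon)$, this integral is zero. Hence $t_x(M_j,U)=m_j$ for all $j$ and almost all $x$. Using \eqref{eq:glue} again,
$$
m_jm_{j+2}\,t(H_j,U)=t(F_j,U)=t(F_j,W_\epsilon)=m_jm_{j+2}\,t(H_j,W_\epsilon)\,.
$$
So $U$ and $W_\epsilon$ have the same densities of all connected graphs with at most $18$ vertices. Densities are multiplicative over components, so the same holds for all graphs with at most $18$ vertices. Theorem~\ref{thm:circle} gives (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:box}]
Fix $\tau\in\mathcal B$. For $G\in\cH\setminus\{K_2\}$ and $0\le\rho\le\lambda$, define a graphon $\Gamma_G(\rho)$ as follows. Give the root of $G$ an interval of length $\rho$, and give each other vertex an interval of length $\lambda$, all disjoint. Let $\Gamma_G(\rho)$ equal $1$ between the intervals of adjacent vertices and $0$ elsewhere.

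The $3n$ graphs need total length at most $3n\cdot5v\cdot\lambda=\sigma$. We place their intervals disjointly inside $[0,\sigma]$. The members of $\cH$ are connected, so their densities in a sum of graphons on disjoint sets of nodes are the sums of their densities.

Let $G'\in\cH\setminus\{K_2\}$. The density $t(G',\Gamma_G(\rho))$ is a polynomial in $\rho$, and Lemma~\ref{lem:marker} gives
\begin{equation}\label{eq:upper}
t(G',\Gamma_G(\rho))=0\ \text{ unless }I(G')\subseteq I(G)\,,\qquad t(G',\Gamma_G(\rho))\le v(G')\,\rho\,.
\end{equation}
The second bound holds because some vertex of $G'$ must fall in the interval of the root. The identity homomorphism gives
\begin{equation}\label{eq:lower}
t(G,\Gamma_G(\rho))\ge\rho\,\lambda^{v(G)-1}\,.
\end{equation}
By \eqref{eq:N}, we have $t(G,\Gamma_G(\lambda))\ge\lambda^{5v}\ge2p^{e(G)}$. So as $\rho$ varies, $t(G,\Gamma_G(\rho))$ takes every value in $[0,2p^{e(G)}]$.

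\emph{Graphs with two indices.} For each $G$ of the form $B_i$ or $F_i$, choose $\rho_G$ with $t(G,\Gamma_G(\rho_G))=\tau_G$. By \eqref{eq:upper}, no other blow-up contributes to the density of $G$.

\emph{Single markers.} Fix $j$. Exactly four graphs $G$ with two indices have $j\in I(G)$, and each of them has $e(G)\ge e(M_j)+e_*$. By \eqref{eq:lower}, such a graph satisfies
$$
\rho_G\,\lambda^{5v}\le\tau_G<2p^{e(M_j)+e_*}\,.
$$
Together with \eqref{eq:upper} and \eqref{eq:N}, this gives
$$
t(M_j,\Gamma_G(\rho_G))\le v\rho_G<\tfrac18\,p^{e(M_j)}\,.
$$
So the four blow-ups contribute less than $\frac12p^{e(M_j)}<\tau_{M_j}$ in total. Choose $\rho_{M_j}$ so that $\Gamma_{M_j}(\rho_{M_j})$ supplies the remainder. By \eqref{eq:upper}, this changes no other constrained density except that of $K_2$.

\emph{The edge density.} The blow-ups have total edge density at most $\sigma^2<\tau_{K_2}$. Divide $(\sigma,1]$ into $\kappa$ equal parts. Put a constant $q\in[0,1]$ between different parts and $0$ within each part. This adds $q(1-1/\kappa)(1-\sigma)^2$ to the edge density, so we can choose $q$ to make the total equal to $\tau_{K_2}$. Every other member of $\cH$ has chromatic number greater than $\kappa$, so its density is unchanged.
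\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:typical}]
(a) We use the following standard facts \citep{Lovasz12,CV11}. The space of graphons up to weak isomorphism is compact in the cut distance, densities are continuous on it, and $S$ is upper semicontinuous. Let $Z_m(\mathcal A)$ be the number of graphs on $m$ labeled vertices whose graphons lie in $\mathcal A$. The large deviation principle for $G(m,1/2)$ \citep[Theorem~2.3]{CV11} states that, for closed $\mathcal C$ and open $\mathcal O$,
$$
\limsup_{m\to\infty}\frac2{m^2}\log Z_m(\mathcal C)\le\sup_{\mathcal C}S\,,\qquad
\liminf_{m\to\infty}\frac2{m^2}\log Z_m(\mathcal O)\ge\sup_{\mathcal O}S\,.
$$
Let
\begin{align*}
\mathcal O_\delta&=\{U:\|\tau(U)-\tau\|_\infty<\delta\}\,,\\
\mathcal C_\delta&=\{U:\|\tau(U)-\tau\|_\infty\le\delta,\ \delta_\square(U,W_\epsilon)\ge\gamma\}\,.
\end{align*}
By Theorem~\ref{thm:main}(b), we have $S<S(W_\epsilon)$ on $\mathcal C_0=\bigcap_{\delta>0}\mathcal C_\delta$. Compactness and upper semicontinuity then give $\sup_{\mathcal C_\delta}S<S(W_\epsilon)$ for all small $\delta$. Since $W_\epsilon\in\mathcal O_\delta$, the ratio $Z_m(\mathcal C_\delta)/Z_m(\mathcal O_\delta)$ tends to zero.

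(b) Let $\tau'\in\mathcal B$ be obtained from $\tau$ by decreasing the coordinate of $B_1$ by an arbitrarily small positive amount. A graphon $U$ with $\tau(U)=\tau'$ violates the inequality in Proposition~\ref{pro:local}(i), so $\|U-p\|_1>\eta$. Its edge density is $p$, so \eqref{eq:concave} gives $s(\tau')\le h(p)-2\eta^2$. By \eqref{eq:gap}, this bound is strictly smaller than $s(\tau)$, and it does not depend on $\tau'$.
\end{proof}

\end{document}
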